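\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ep}{\epsilon}
\newcommand{\qq}{\check q}
\newcommand{\se}{\mathsf{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
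\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ar}{Area}

\begin{document}
\title[On the spectral determinant of a quantized mirror curve]{On the spectral determinant of the quantized mirror curve of a toric Calabi--Yau threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{39A70, 47B10, 14J33, 14N35}
\keywords{Weyl operators, functional-difference operator, mirror curve, Jost solutions, Fredholm determinant, topological vertex, quantum periods.}

\begin{abstract}
To a convex lattice polygon one attaches a Laurent polynomial $H$ in two self-adjoint Weyl operators, the quantized mirror curve of a toric Calabi--Yau threefold. Grassi, Hatsuda and Mari\~no in genus one, and Codesido, Grassi and Mari\~no in general, conjectured an exact formula for the Fredholm determinant of $H$ in terms of the topological string. We prove this formula for every polygon, near each of its large radius points, with the Nekrasov--Shatashvili free energy defined by the quantum periods of the curve. It holds as an identity of convergent series for all $\hbar>0$ outside an explicit set of Hausdorff dimension zero, and as a limit at the remaining $\hbar$. The proof is a scattering theory on the tropical curve, in which the minors of the scattering matrix at a vertex are given by the topological vertex.
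\end{abstract}
\maketitle

\section{Introduction}
For the one-dimensional Schr\"odinger operator, both the resolvent and the Fredholm determinant are expressed through the Jost solutions. Faddeev and Takhtajan \cite{FT} carried the first half of this classical picture over to the functional-difference operator $U+U^{-1}+V$ of Liouville theory, where $U$ and $V$ are self-adjoint Weyl operators. Their resolvent kernel is a bilinear expression in solutions divided by a hyperbolic sine.

A large family of operators of the same nature comes from local mirror symmetry \cite{ADKMV,ACDKV}. Let $\Delta$ be the set of lattice points of a convex lattice polygon, and let $\Delta^\circ\neq\emptyset$ be the set of interior ones. The operator
\begin{equation}\label{H}
(H\psi)(x)=\sum_{m\in\Delta}c_m\,e^{m_1(x+i\hbar m_2/2)}\,\psi(x+i\hbar m_2)
\end{equation}
quantizes the curve $\sum c_me^{m_1x+m_2y}=0$ of genus $|\Delta^\circ|$. This curve is the mirror of a toric Calabi--Yau threefold $X$. The boundary coefficients, called masses, are assumed positive. If $H_\partial$ is the boundary part of $H$, the spectral determinant $\Xi=\det(H_\partial^{-1/2}HH_\partial^{-1/2})$ is an entire function of the interior coefficients.

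The topological string/spectral theory correspondence was conjectured in \cite{GHM} for genus one and in \cite{CGM} for all genera, following the work \cite{HMMO} on the ABJM matrix model. It states that, up to a factor depending only on $\hbar$ and the masses,
\begin{equation}\label{conj}
\Xi=\sum_{\bn\in\ZZ^{\Delta^\circ}}e^{J(\mu+2\pi i\bn)}\,Z(\mu+2\pi i\bn).
\end{equation}
Here $\mu_m=\log c_m+\cdots$ is the quantum mirror map, and $Z$ is the all-genus Gromov--Witten partition function of $X$ at string coupling $4\pi^2/\hbar$. The function $J$ is built from the Nekrasov--Shatashvili free energy $F$ of \cite{NS,ACDKV}:
$$J=\text{a cubic polynomial}+\frac1{2\pi}\Big(\sum_{m\in\Delta}\mu_m\frac{\partial}{\partial\mu_m}+\hbar\frac{\partial}{\partial\hbar}-1\Big)F.$$
Formula \eqref{conj} contains the exact quantization condition for $H$, and it is the basis of a proposed non-perturbative definition of the topological string. See \cite{M} for a survey.

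The results in the literature concern parts or limits of this conjecture. The trace class property was proved for many polygons in \cite{KM,LST}. A four-dimensional limit of \eqref{conj} was established for local $\PP^1\times\PP^1$ in \cite{BGT} and for the geometries $Y^{N,0}$ in \cite{GGH}. Consequences of the conjecture were related to regulators on $K_2$ in \cite{DKS}. The eigenvalue problem for local $\PP^2$ at complex $\hbar$ was studied by modular duality in \cite{KS}. Formal relations between the two free energies and the quantum curve were recently obtained in genus one \cite{FGZ,GZ}.

Here we prove \eqref{conj} for every polygon and every regular unimodular triangulation of it (Theorem \ref{main}). The identity holds in a neighborhood of the large radius point which does not depend on $\hbar$, and the convergence of all the series is part of the result. Two qualifications should be kept in mind. First, we define $F$ by the quantum periods of the curve. In \cite{GHM,CGM} it is also expressed through the refined BPS invariants of $X$. The agreement of the two descriptions is the mirror symmetry statement of \cite{ACDKV}; it involves no Hilbert space, and we do not prove it. Second, the coefficients of $F$ and $Z$ have poles at rational $\hbar/2\pi$. At these values, and at certain Liouville values, we obtain \eqref{conj} as a limit of the whole sum, and we do not show that the limit may be taken term by term.

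We now describe the contents. Section \ref{basic} fixes the notation for Weyl operators, the tropical curve and the topological vertex. Section \ref{free} treats the two-term operators, which play the role of free operators, one for each edge of the tropical curve. The dual Weyl operators of Faddeev \cite{F} act on their solutions.

In Section \ref{operator} we define $\Xi$ and construct Jost solutions of $H\psi=0$ along each edge. We then show that the scattering at a vertex is rigid (Proposition \ref{vertex}). Because it commutes with the dual Weyl operators, it is given by the topological vertex up to one constant on each leg, and these constants add up to the quantum $B$-periods. The idea that the vertex is a fermionic state fixed by Ward identities, and the sum over fermion fluxes, are due to \cite{ADKMV}; the fermionic formula for the vertex was proved in \cite{WYZ}.

In Section \ref{determinant} we glue the vertices into a determinant $\tau$, much as pairs of pants are glued in \cite{GL}, and we extend the resolvent formula of \cite{FT} to $H$. This writes $d\log\Xi$ as an integral of Malgrange type (cf.\ \cite{B}), which we evaluate exactly in Proposition \ref{trace}. The main theorem follows.

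\section{Basic concepts and notations}\label{basic}
\subsection{Weyl operators}
Put
$$\ep=i\hbar,\qquad \theta=2\pi/\hbar,\qquad q=e^{\ep},\qquad \qq=e^{2\pi i\theta}.$$
Powers of $q$ and $\qq$ are defined by these exponents. We write $f^+(x)=f(x+\ep)$, $\nabla f=f^+-f$ and $a\wedge b=a_1b_2-a_2b_1$. For $a\in\RR^2$ let
$$(W_a\psi)(x)=e^{a_1(x+\ep a_2/2)}\psi(x+\ep a_2),\qquad\text{so that}\quad W_aW_b=q^{-a\wedge b/2}W_{a+b}.$$
These operators are symmetric and positive on the space $\cD\subset L^2(\RR)$ of entire functions which decay faster than any exponential in each horizontal strip. The dual operators $\check W_n=W_{\theta n}$, $n\in\ZZ^2$, commute with all $W_m$, $m\in\ZZ^2$. We call a function of $x$ \emph{periodic} if some positive integer multiple of $2\pi i$ is a period of it.

We call $\hbar>0$ \emph{admissible} if $|q^k-1|^{1/k}\to1$ as $k\to\infty$. Otherwise $\hbar/2\pi$ is rational or Liouville, so the exceptional set has Hausdorff dimension zero. For admissible $\hbar$, neither $q$ nor $\qq$ is a root of unity.

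For $z\in\RR^2$ let $\cA_z$ be the Banach algebra of series $a=\sum_{n\in\ZZ^2}a_nW_n$ with the norm $\|a\|_z=\sum|a_n|e^{n\cdot z}$. The constant term $\la a\ra=a_0$ is a trace. Hence
\begin{equation}\label{log}
\la\log ab\ra=\la\log a\ra+\la\log b\ra\qquad\text{if}\quad\|a-1\|_z,\ \|b-1\|_z\le\tfrac13 .
\end{equation}

\subsection{The tropical curve}\label{tropical}
We assume that $0\in\Delta^\circ$. The group $\mathrm{SL}(2,\ZZ)$ acts on the $W_m$ by unitary equivalences preserving $\cD$. We may therefore assume that the points of $\Delta$ have distinct heights $m_2$.

Fix a triangulation which uses all the points of $\Delta$ and is regular. The latter means that the cone $\cK$ of those $\mu\in\RR^\Delta$ whose piecewise linear interpolation is strictly concave across every interior edge is non-empty. The triangulation defines the smooth threefold $X$. For $\mu\in\cK$, the corner locus of
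$$\cT(z)=\max_m(\mu_m+m\cdot z),\qquad z=(x,y),$$
is a trivalent graph, the tropical curve. Its vertices $z_v=(\xi_v,\eta_v)$ correspond to the triangles $v$, its edges to the edges $e=\{m,m'\}$ of the triangulation, and its faces to the points of $\Delta$. The face of $m\in\Delta^\circ$ is bounded. We denote its area by $\Ar_m$ and the number of its sides by $\chi_m$. The edge $e$ lies on a line $y=y_e(x)$ of slope $\sigma_e$, and we put
$$s_e=|m_2'-m_2|,\qquad \cT_e(x)=\mu_m+m_1x+m_2y_e(x).$$

Let $v=(m,m',m'')$ be listed counterclockwise, and let $l=m'-m$. The edge $e=\{m,m'\}$ leaves $z_v$ in the direction $(l_2,-l_1)$. If $e$ is bounded and $v'=(m',m,m''')$ is its other end, we define $t_e$ and $f_e\in\ZZ$ by
\begin{equation}\label{frame}
z_{v'}=z_v+t_e(l_2,-l_1),\qquad m''+m'''=(1+f_e)m+(1-f_e)m'.
\end{equation}
The sign of $f_e$ changes when $v$ and $v'$ are exchanged. The $t_e$ are the K\"ahler parameters, and $\cK=\{t_e>0\}$. All these quantities are polynomials in $\mu$ and $x$. We use them for complex values too, and then words such as ``left'' and ``distance'' refer to real parts. Put
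$$\Omega_T=\{\mu\in\CC^\Delta:\ \re t_e>T\ \text{ for all bounded } e\}.$$

If $n\notin v$, the linear function $\cT(z_v)-\mu_n-n\cdot z_v$ is positive on $\cK$, so it is at least $\mathrm{const}\cdot\min t_e$. Thus for large $T$ three of the monomials $e^{\mu_n+n\cdot z}$ dominate near a vertex, two along an edge away from its ends, and one inside a face.

The \emph{quantum mirror map} \cite{ACDKV} is
\begin{equation}\label{mirror}
\mu_m=\log c_m+\la\log(Hc_m^{-1}W_m^{-1})\ra,\qquad m\in\Delta,
\end{equation}
where the logarithm is taken in $\cA_z$ with $z$ deep in the face of $m$. The second term is a power series in monomials of the $c_n$ which are exponentially small in $T$, and it converges uniformly in $\hbar>0$. So for large $T$ we can invert \eqref{mirror} and use $\mu\in\Omega_T$ as coordinates. Real $\mu$ correspond to positive $c$, and $c$ is $2\pi i$-periodic in each $\mu_m$. For a boundary point $m$, the value $\mu_m$ depends only on the masses.

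\subsection{The topological vertex}
For a partition $\lambda$ put $\varkappa(\lambda)=\sum_j\lambda_j(\lambda_j-2j+1)$, and for $k\ne0$ put
$$p_k[\lambda]=\frac1{\qq^{k/2}-\qq^{-k/2}}+\sum_j\big(\qq^{k(\lambda_j-j+\frac12)}-\qq^{k(-j+\frac12)}\big).$$
One has $p_{-k}[\lambda]=-p_k[\lambda^t]$. Denote by $s[\lambda]$ the value of a symmetric function $s$ at $p_k=p_k[\lambda]$. The topological vertex \cite{AKMV}, with the legs listed counterclockwise, is
\begin{equation}\label{C}
C(\lambda^1,\lambda^2,\lambda^3)=\qq^{\varkappa(\lambda^2)/2}\,s_{\lambda^3}[\emptyset]\sum_\nu s_{\lambda^1/\nu}[(\lambda^3)^t]\;s_{(\lambda^2)^t/\nu}[\lambda^3].
\end{equation}
On each bounded edge put a partition $\lambda_e$ at the end $v$ and its transpose at the end $v'$. On unbounded edges put $\emptyset$. We define
\begin{equation}\label{Z}
Z(\mu)=\sum_{\{\lambda_e\}}\ \prod_e e^{-\theta t_e|\lambda_e|}\,\qq^{f_e\varkappa(\lambda_e)/2}\ \prod_vC(\lambda_v^1,\lambda_v^2,\lambda_v^3).
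\end{equation}
The usual edge weight has $((-1)^{f_e+1}Q_e)^{|\lambda_e|}$ in place of the exponential. So $Z$ is the reduced Gromov--Witten partition function of $X$ (see \cite{AKMV,MOOP}) at $Q_e=(-1)^{f_e+1}e^{-2\pi t_e/\hbar}$. This sign is the $B$-field of \cite{HMMO}.

\section{The two-term operators}\label{free}
\subsection{The free solutions}
For an edge $e=\{m,m'\}$ put $H_e=e^{\mu_m}W_m+e^{\mu_{m'}}W_{m'}$. For any vertex $v$ put
$$S_{v,e}(x)=\frac1\ep\int_{\xi_v}^xy_e(x')\,dx'-\frac12\big(\cT_e(x)-\cT_e(\xi_v)\big).$$
Then
\begin{equation}\label{shift}
S_{v,e}(x+j\ep)=S_{v,e}(x)+jy_e(x)+\tfrac\ep2(\sigma_ej^2-\cT_e'j).
\end{equation}
It follows that $H_e$ annihilates $e^{S_{v,e}+\rho x}$ whenever $\omega=e^{\ep\rho}$ satisfies $\omega^{s_e}=-1$. If $v$ is an end of $e$ and $l$ is as in Section \ref{tropical}, these solutions are, up to constants,
$$\psi^0_r(x)=\exp\big(S_{v,e}(x)-\theta r(x-\xi_v)/l_2\big),\qquad r\in\ZZ+\tfrac12 .$$
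We call the modes with $r>0$ \emph{decaying} and those with $r<0$ \emph{growing}, as seen from $v$.

\subsection{The action of the dual operators}
Direct substitution gives
\begin{equation}\label{dual}
e^{-\theta n\cdot z_v}\check W_n\psi^0_r=e^{-\pi i\,n_2(m\wedge m')/l_2}\;\qq^{-n_2(r-k/2)/l_2}\;\psi^0_{r-k},\qquad k=n\wedge l.
\end{equation}
Number the sides of $v$ counterclockwise by $i\in\ZZ/3$. For the side $l^i$ going from $m$ to $m'$ put
$$Y_i=(-1)^{m\wedge m'}e^{-\theta l^i\cdot z_v}\check W_{l^i}.$$

\begin{lemma}\label{modes}
There are multiples $\se^v_r$ of $\psi^0_r$, with factors of modulus one which do not depend on $\mu$, with the following properties.
\begin{itemize}
\item[(i)] On the $i$-th leg of $v$,
$$Y_i\se^v_r=\qq^{-r}\se^v_r,\qquad Y_{i-1}\se^v_r=\se^v_{r-1},\qquad Y_{i+1}\se^v_r=-\qq^{\,r+1/2}\se^v_{r+1}.$$
\item[(ii)] On a bounded edge $\se^v_r=U^0_r\se^{v'}_{-r}$, where, up to a factor independent of $r$ and $\mu$,
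$$U^0_r=(-1)^{r-1/2}\,e^{S_{v,e}(\xi_{v'})-\theta t_er}\,\qq^{f_er^2/2}.$$
\end{itemize}
\end{lemma}
\begin{proof}
The first formula in (i) is \eqref{dual}. Since $l^{i-1}\wedge l^i=1$, the second can be taken as the definition of the factors. The three numbers $m\wedge m'$ add up to $1$, so $Y_{i-1}Y_iY_{i+1}=-\qq^{-1/2}$. This gives the third formula.

The sides preceding $e$ in $v$ and $v'$ are $n=m-m''$ and $n'=m'-m'''$. By \eqref{frame},
$$n+n'=f_el,\qquad n'\wedge n=-f_e,\qquad n\cdot z_v+n'\cdot z_{v'}=f_e\,l\cdot z_v-t_e,$$
and $m''\wedge m+m'''\wedge m'+f_e\,m\wedge m'$ is odd. Therefore $Y^{v'}_{i-1}Y^v_{i-1}=-e^{\theta t_e}\qq^{f_e/2}(Y_i^v)^{f_e}$. Applying this to $\se_r^v$ we get $U^0_{r-1}/U^0_r=-e^{\theta t_e}\qq^{f_e(1/2-r)}$. The dependence on $\mu$ is read off from the definition of $\psi^0_r$.
\end{proof}

\section{The operator $H$}\label{operator}
\subsection{The spectral determinant}
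Let $H_\partial$ be the Friedrichs extension from $\cD$ of the boundary part of \eqref{H}. For $m\in\Delta^\circ$ define $B_m=H_\partial^{-1/2}W_mH_\partial^{-1/2}$ by its quadratic form, and put
$$\Xi=\det\Big(I+\sum_{m\in\Delta^\circ}c_mB_m\Big).$$
This is the determinant of \cite{CGM} written symmetrically. In genus one it equals $\det(I+c_0H_\partial^{-1})$.

\begin{lemma}\label{det}
For every $\hbar>0$ the operators $B_m$ are of trace class. The function $\Xi$ is entire in the interior coefficients, real analytic in the masses, and continuous in $\hbar$.
\end{lemma}
\begin{proof}
As in \cite{LST}, we use the Gaussian coherent states $\zeta_z$, $z\in\RR^2$. They satisfy $(W_a\zeta_z,\zeta_z)=e^{a\cdot z+\hbar|a|^2/4}$ and
\begin{equation}\label{wick}
(W_a\psi,\psi)=\frac{e^{-\hbar|a|^2/4}}{2\pi\hbar}\int e^{a\cdot z}|(\psi,\zeta_z)|^2dz .
\end{equation}
Hence $H_\partial\ge\mathrm{const}>0$. The inequality $H_\partial\ge c_nW_n$ gives $(H_\partial^{-1}\zeta_z,\zeta_z)\le Ce^{-n\cdot z}$ for each boundary point $n$. Therefore
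$$\Tr B_m\le C\int\exp\big(m\cdot z-\max_n n\cdot z\big)dz<\infty.$$
The forms $H_\partial$ for different masses are equivalent and depend linearly on the masses, which gives analyticity.

For continuity, rescale $x$ by $\sqrt\hbar$ so that the $\zeta_z$ do not depend on $\hbar$. The form domain of $H_\partial$ consists of all $\psi$ for which the integrals \eqref{wick}, $a\in\Delta$, are finite. Indeed, dilating the Bargmann transform of such a $\psi$ by a factor tending to $1$ from below gives elements of $\cD$ which tend to $\psi$ and have bounded forms. Now let $\hbar_k\to\hbar$. A weak limit point of $H_\partial(\hbar_k)^{-1}f$ lies in the form domain by Fatou's lemma, and testing against $\cD$ shows that it equals $H_\partial(\hbar)^{-1}f$. So the kernel $(H_\partial^{-1}\zeta_z,\zeta_{z'})$ is continuous in $\hbar$. By \eqref{wick}, $\Xi$ is the Fredholm series of this kernel with an explicit weight. Hadamard's inequality and the bound above allow us to apply dominated convergence.
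\end{proof}

From now on $\hbar$ is admissible. The large constants $R$ and $T$ below are chosen in this order and do not depend on $\hbar$.

\subsection{The Jost solutions}
We begin with a form of the Weierstrass preparation theorem. Given a primitive $\ell\in\ZZ^2$, call $\ell\cdot n$ the degree of $W_n$.

\begin{lemma}\label{division}
Let $z_+-z_-$ be a positive multiple of $\ell$. Suppose that $H=(1+w_\pm)c_{m^\pm}W_{m^\pm}$ with $\|w_\pm\|_{z_\pm}\le\frac1{10}$. Then there is a series $u$, with $\|u\|_z\le\frac14$ for all $z\in[z_-,z_+]$, such that $P=(1+u)H$ contains only degrees between $\ell\cdot m^-$ and $\ell\cdot m^+$. The series $(1+u)^{-1}$ contains finitely many degrees.
\end{lemma}
\begin{proof}
Let $[\,\cdot\,]_\pm$ be the parts of positive and negative degree. It suffices to solve
\begin{equation}\label{iter}
u=-[(1+u)w_+]_+-[(1+u)w_-]_- .
\end{equation}
The norm $\|[u]_+\|_{z_+}+\|[u]_-\|_{z_-}$ dominates $\|u\|_z$ on the segment, and in this norm the right side is a contraction with constant $\frac15$. Computing $(1+u)^{-1}=HP^{-1}$ in $\cA_{z_+}$ bounds its degrees from above, and computing it in $\cA_{z_-}$ bounds them from below.
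\end{proof}

For an edge $e=\{m,m'\}$ fix $\ell$ with $\ell\cdot(m'-m)=1$, and a monomial $\mathsf X=W_n$ with $n$ primitive and $\ell\cdot n=0$. Let $z$ be a point of $e$ at horizontal distance more than $R$ from its ends. Lemma \ref{division} applies with $z_\pm$ at a fixed large distance on the two sides of $z$, and the resulting series $u$ does not depend on $z$. We get
$$(1+u)H=p_0(\mathsf X)e^{\mu_m}W_m+p_1(\mathsf X)e^{\mu_{m'}}W_{m'} .$$
By \eqref{log} and \eqref{mirror}, both $\la\log p_0\ra$ and $\la\log p_1\ra$ equal $\la\log(1+u)\ra$. So $\log(p_0/p_1)=\sum_{k\neq0}b_k\mathsf X^k$. Since $\hbar$ is admissible, the series
$$G_e=\exp\sum_{k\ne0}\frac{b_k\mathsf X^k}{q^{k\,n\wedge m'}-q^{k\,n\wedge m}}$$
converges in $\cA_z$ on the same open part of $e$, and $HG_e\in\cA_zH_e$.

By \eqref{shift}, the algebra $\cA_z$ acts on products of $\psi^0_r$ with absolutely convergent Fourier series on the line $\re x=z_1$. Hence the \emph{Jost solutions}
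$$\psi^v_{e,r}=G_e\se^v_r=h_{e,\omega}(x)\,\se^v_r(x)$$
satisfy $H\psi=0$ in the vertical strip over this part of $e$. The factor $h_{e,\omega}$ is periodic, is not identically zero, and depends on $r$ only through $\omega$. The dual operators commute with $G_e$, so Lemma \ref{modes} holds for the Jost solutions as well. On an unbounded edge we take $\mathsf X$ to decay at infinity. Then $p_0$ and $p_1$ contain no negative powers of $\mathsf X$, and $h_{e,\omega}\to1$ at infinity.

\subsection{The Casorati determinant}
Write $H=\sum a_j(x)W_{(0,j)}$ with $j_-\le j\le j_+$, and put $N=j_+-j_-$. Each $a_j$ is an exponential or zero. For the vector $\vec\psi=(\psi(x+j\ep))_{j_-\le j<j_+}$, the equation $H\psi=0$ reads $\vec\psi^{\,+}=M\vec\psi$ with an invertible companion matrix $M(x)$.

A \emph{gap} is a component of the set of $x\in\CC$ with $|\re(x-\xi_v)|>R$ for all $v$. The edges lying over a gap form a chain in $\Delta$ from the lowest point to the highest. So each $j$ with $j_-\le j<j_+$ satisfies $m_2\le j<m_2'$ for exactly one of them, which we call $e(j)$, and there are $N$ pairs $\alpha=(e,\omega)$. Writing $S_e$ for $S_{v,e}$, we define the \emph{Jost matrix}
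\begin{equation}\label{jost}
\mathsf J_{j\alpha}(x)=\omega^jh_{e,\omega}(x+j\ep)\,e^{S_e(x+j\ep)} .
\end{equation}
It satisfies $\mathsf J^+=M\mathsf J\,\mathrm{diag}(\omega^{-1})$.

\begin{lemma}\label{casorati}
The Jost matrix is invertible on the gap. Consequently every solution holomorphic on the gap has a unique expansion in the Jost solutions.
\end{lemma}
\begin{proof}
The columns $p_\alpha$ of $\mathsf Je^{-S}$ are periodic, and $Mp_\alpha=\lambda_\alpha p_\alpha^+$ with $\lambda_\alpha=\omega e^{\nabla S_e}$. Suppose they are dependent over the periodic meromorphic functions, and take a shortest relation. Comparing its image under $M$ with its shift by $\ep$, we find a periodic $f\neq0$ with $f^+/f=\lambda_\alpha/\lambda_{\alpha'}$ for some $\alpha\ne\alpha'$. Averaging $\log|f^+/f|$ over a vertical line gives $\re y_e=\re y_{e'}$, so $e=e'$. Then $f^{s_e}$ has a dense group of imaginary periods and is constant, which forces $\omega=\omega'$. This contradiction shows that $\det\mathsf J\not\equiv0$. The zero set of $\det\mathsf J$ is invariant under the same dense group, so it is empty. The expansion of a solution is the Fourier series of $\mathsf J^{-1}\vec\psi$.
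\end{proof}

We also need the leading behavior of $\mathsf J$. Put $E_e=S_e+\cT_e-\frac12y_e$ and $D_j=S_{e(j)}(x+j\ep)-E_{e(j)}$, and write
\begin{equation}\label{Gamma}
\mathsf J=e^D\,\Gamma\,e^E
\end{equation}
with diagonal $D$ and $E$. When we pass from an edge to the next one across the face of $m$, the quantity $(j+\frac12)y_e-\cT_e$ changes by $j+\frac12-m_2$ times the change of $y_e$. So by \eqref{shift}, $\Gamma_{j\alpha}$ is $\omega^jh_{e,\omega}(x+j\ep)$ times an exponential. This exponential equals $1$ for $e=e(j)$ and has modulus at most $\exp(-\frac12|\re(y_e-y_{e(j)})|)$.

Thus, when the $y_e$ are far apart and the $h_{e,\omega}$ are close to $1$, the matrix $\Gamma$ is close to a block diagonal matrix with Vandermonde blocks $(\omega^j)$. By Cramer's rule, $\Gamma^{-1}$ then obeys the same bound up to a constant. This applies at infinity in the two unbounded gaps, where we get
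\begin{equation}\label{ends}
|\mathsf J_{j\alpha}|\le C|e^{S_e+jy_e}|,\qquad |(\mathsf J^{-1})_{\alpha j_-}|\le C|a_{j_-}e^{-S_e-\cT_e}| .
\end{equation}
In these gaps $\Gamma$ tends exponentially to a limit which depends only on the masses.

\subsection{The scattering at a vertex}
Apply Lemma \ref{division} with $\ell=(0,1)$ and with $z_\pm$ at a fixed large distance above and below a vertex $v$. In the strip $|\re(x-\xi_v)|<2R$ we obtain a difference operator $P_v$ with $2\pi i$-periodic coefficients, of which the two extreme ones do not vanish. Its order $s_*$ is the height of the triangle $v$, and it divides $H$ on the right.

The Jost solutions on the three legs of $v$ are annihilated by $P_v=(1+u)H$. The proof of Lemma \ref{casorati} applies to $P_v$. So a solution of $P_v\psi=0$ in the strip expands, near the two sides of the strip, in these Jost solutions. This gives a series $\sum_r\phi_{e,r}\psi^v_{e,r}$ for each leg. Let $\cW_v$ be the space of solutions which contain finitely many growing modes. We compare $H$ with the three-term operator $H_v=\sum_{m\in v}e^{\mu_m}W_m$.

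\begin{proposition}\label{vertex}
For $\mu\in\Omega_T$ the space $\cW_v$ has the following structure.
\begin{itemize}
\item[(i)] The growing coefficients of an element of $\cW_v$ can be prescribed arbitrarily and determine it. So the decaying coefficients are obtained from them by a matrix $A_v$.
\item[(ii)] There are holomorphic functions $\beta_{v,e}(\mu)$ such that, in the bases $e^{\beta_{v,e}}\psi^v_{e,r}$, the matrix $A_v$ coincides with that of $H_v$. It is then independent of $\mu$, and $|(A_v)_{rr'}|\le Ce^{2\theta R(|r|+|r'|)}$.
\item[(iii)] Let $\lambda^i$ have Frobenius coordinates $(a^i_k|b^i_k)$. The minor of $A_v$ with rows $a^i_k+\frac12$ and columns $-b^i_k-\frac12$ on the $i$-th leg equals $(-1)^{\sum b^i_k}\,C(\lambda^1,\lambda^2,\lambda^3)$.
\end{itemize}
\end{proposition}
\begin{proof}
(i) The solutions of $P_v\psi=0$ form a vector bundle of rank $s_*$ on an annulus in the variable $e^{\theta x}$. For $d\in\ZZ^3$, extend it to $\PP^1$ by allowing on the $i$-th leg the modes with $r>-d_i$. Let $\cW(d)\subset\cW_v$ be the space of global sections. It is zero when all $d_i$ are very negative and non-zero when they are very positive. Its dimension grows by at most one when some $d_i$ grows by one.

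The $Y_i$ commute with $P_v$. By Lemma \ref{modes}(i) they identify all the spaces $\cW(d)$ with the same $|d|=d_1+d_2+d_3$. Take $d$ with $\cW(d)\ne0$ and $|d|$ minimal. Then $\cW(d)$ is spanned by one solution $\varphi$, and the mode $r_i=\frac12-d_i$ occurs in $\varphi$ for each $i$. The solutions $\varphi$, $Y_3\varphi$, $Y_2^{-1}\varphi$ lie in $\cW(d_1+1,d_2,d_3)$, which has dimension at most two. So there is a non-trivial relation
\begin{equation}\label{three}
k_0\varphi+k_1Y_3\varphi+k_2Y_2^{-1}\varphi=0 .
\end{equation}
Its leading terms on the three legs give
$$k_1=\qq^{\frac12-r_1}k_2,\qquad k_0=-\qq^{\,r_2}k_2,\qquad k_0=-\qq^{-r_3}k_1 .$$
Since $\qq$ is not a root of unity, $r_1+r_2+r_3=\frac12$, that is, $|d|=1$. Now any $\cW(d)$ with $|d|\ge0$ contains $|d|$ images of $\varphi$ under monomials in the $Y_i$ with distinct leading modes on the first leg. So $\dim\cW(d)=|d|$, which proves (i). It also shows that the images of $\varphi$ span $\cW_v$.

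(ii) The coefficients in \eqref{three} are the same for $H$ and for $H_v$. On each leg, \eqref{three} is a recursion which determines the series of $\varphi$ from its leading coefficient. So the series for $H$ and $H_v$ differ by non-zero constants $e^{\beta_{v,e}}$, and the same then holds for all of $\cW_v$. One leg of $v$ is alone on its side of the strip; we call it $e_*$ and normalize $\beta_{v,e_*}=0$.

Conjugating by $\psi\mapsto e^{\eta_v(x-\xi_v)/\ep}\psi(x-\xi_v)$ and rescaling $H$, we can make $\mu_m=0$ for $m\in v$. Then $H_v$ does not depend on $\mu$. The whole construction makes sense when the remaining coefficients $c_n$, $n\notin v$, range over a small polydisc, whose center corresponds to $H_v$. As $\dim\cW(d)$ is constant, $\varphi$ can be chosen holomorphically on the polydisc by Grauert's theorem. So the $\beta_{v,e}$ are power series in these $c_n$ without constant term.

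The bundle with $d=0$ has no sections, and its twist by $\mathcal O(1)$ has $s_*$ of them. Hence the twist is trivial, and its sections form a fundamental system of $P_v$ in the whole strip. In this frame, the solution with given growing parts is a Cauchy integral over the lines $|\re(x-\xi_v)|=\frac32R$. This gives the bound on $A_v$. It also shows that (i) extends to infinite growing parts which converge in the strip.

(iii) The semi-infinite wedge $|\cW\ra$ of $\cW_v$ lies in the completed Fock space of three fermions. Its component of charge $(0,0,0)$ is $\sum w(\lambda^1,\lambda^2,\lambda^3)\,s_{\lambda^1}\otimes s_{\lambda^2}\otimes s_{\lambda^3}$, where $w$ is the minor in question times $(-1)^{\sum b^i_k}$. Since $\cW_v$ is invariant under monomials in the $Y_i$, the vector $|\cW\ra$ is an eigenvector of their second quantizations.

Regularize the operator $Y_i^k$ on the $i$-th leg so that its eigenvalue on $s_\lambda$ is $p_{-k}[\lambda]$. Then the second quantized monomials obey the original commutation relations whenever their product is not a scalar \cite[\S2]{OP}. For $k\neq0$, the operator $Y_3^k$ is a non-zero multiple of $[Y_3^kY_2,Y_2^{-1}]$. Hence it annihilates $|\cW\ra$.

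By Lemma \ref{modes}(i), $Y_3^k$ acts on the first leg as the boson $\alpha_k$, where $\alpha_k=k\,\partial/\partial p_k$ and $\alpha_{-k}=p_k$ for $k>0$. On the second leg it acts as $\mathsf D\alpha_{-k}\mathsf D^{-1}$, where $\mathsf Ds_\lambda=(-1)^{|\lambda|}\qq^{\varkappa(\lambda)/2}s_\lambda$. These first order equations show that the coefficient of $s_{\lambda^3}$ is
$$w(\emptyset,\emptyset,\lambda^3)\,(1\otimes\mathsf D)\exp\sum_{k>0}\frac1k\Big(p^{(1)}_kp_k[(\lambda^3)^t]-p^{(2)}_kp_k[\lambda^3]-p^{(1)}_kp^{(2)}_k\Big).$$
In particular $w(\lambda,\emptyset,\emptyset)=s_\lambda[\emptyset]$. The argument is cyclically symmetric, so $w(\emptyset,\emptyset,\lambda)=s_\lambda[\emptyset]$ too. The Cauchy identity now gives \eqref{C}.
\end{proof}

From now on we expand solutions in the bases $e^{\beta_{v,e}}\psi^v_{e,r}$.

\subsection{The quantum periods}\label{periods}
For a bounded edge directed from $v$ to $v'$ put $\gamma_e=S_{v,e}(\xi_{v'})+\beta_{v,e}-\beta_{v',e}$. The \emph{quantum $B$-period} of $m\in\Delta^\circ$ is
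\begin{equation}\label{Pi}
\Pi_m=i\sum_e\gamma_e=\frac{\Ar_m}\hbar+\Pi^{\rm inst}_m,\qquad \Pi_m^{\rm inst}=\sum_d\Pi_{m,d}(\hbar)\,e^{d\cdot\mu},
\end{equation}
where the boundary of the face is traversed clockwise. By the proof of Proposition \ref{vertex}(ii), the last series converges in $\Omega_T$ and runs over $d\in\ZZ^\Delta$ with $d\cdot\mu<0$ on $\cK$. We now describe the constants $\beta_{v,e}$ without the dual operators.

Let $\cK'\subset\cK$ be an open subcone on which the $\xi_v$ are distinct and have a fixed order. Let $\Omega'$ be the set of $\mu\in\Omega_T$ with $\re\mu\in\cK'$ for which the $\xi_v$ are more than $5R$ apart. For $\mu\in\Omega'$, the \emph{zone} of $v$ is the strip around $v$ together with the two adjacent gaps. We also regard each unbounded gap as an \emph{outer zone}, attached to a fictitious vertex with $\xi_v=0$. Put $\beta_{v,e}=0$ if $v$ is not an end of $e$. On each gap of the zone of $v$ put $\Psi_v=\mathsf J\,\mathrm{diag}(e^{\beta_{v,e}})$, with $S_e=S_{v,e}$ in \eqref{jost}.

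We compare $\Psi_v$ with a block diagonal model $\Phi_v$. An edge which does not end at $v$ contributes the scalar block $e^{S_{v,e}}$ of size $s_e$. The vertex contributes the Jost matrix of $H_v$ with its $j$-th row multiplied by $e^{-\tilde D_j}$, where
$$\tilde D_j=j\eta_v+(j-j_1+1)\sigma_{e(j)}(x-\xi_v),\qquad j_0\le j<j_2 .$$
Here $j_0<j_1<j_2$ are the heights of the points of $v$, and $e(j)$ refers to the side with two legs. Rescaling the companion matrix of $H_v$ by $e^{\tilde D}$, we find that on both gaps
\begin{equation}\label{model}
\Phi_v^+=M_v\Phi_v\,\mathrm{diag}(\omega^{-1}),\qquad M_v=M_v^0e^\Lambda,\qquad\Lambda=\eta+\sigma(x-\xi_v).
\end{equation}
The matrix $\Lambda$ is diagonal, with entries $y_e(x)$ and $y_{e(j)}(x)$. The matrix $\eta$ is scalar in each block, and $M_v^0$ depends only on $\hbar$. Moreover, $e^{-\eta(x-\xi_v)/\ep}\Phi_v$ depends on $x$ and $\mu$ only through $x-\xi_v$.

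\begin{lemma}\label{gauge}
The matrices $\Psi_v\Phi_v^{-1}$ on the two gaps are restrictions of one periodic, holomorphic, invertible matrix $G_v$ on the zone, and $M=G_v^+M_vG_v^{-1}$.
\end{lemma}
\begin{proof}
Take the fundamental system of $P_v$ from the proof of Proposition \ref{vertex}(ii), and the one for $H_v$ with the same expansions. Complete them by the columns of $\Psi_v$ and $\Phi_v$ which belong to the other edges, and rescale the rows of the second by $e^{-\tilde D}$. We get matrices $\Theta$ and $\Theta_0$, holomorphic in the strip around $v$, with $\Theta_0$ invertible. Near each side, $\Theta\Theta_0^{-1}=\Psi_v\Phi_v^{-1}$, which is periodic. Invertibility follows as in Lemma \ref{casorati}.
\end{proof}

\begin{remark}
Thus $G_v$ is a difference operator, regular on the pair of pants attached to $v$, which carries solutions of $H_v$ to solutions of $H$. Applied to the WKB solution of $H_v$, it gives that of $H$, with the connection constants between the legs multiplied by $e^{\beta_{v,e}}$. So $e^{-i\Pi_m}$ is the monodromy of the WKB solution around the face of $m$, up to a factor depending only on $\hbar$. This is the meaning of a quantum period in \cite{ACDKV}.
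\end{remark}

We shall have to differentiate in $\hbar$, and we do this term by term. Call a function on a gap \emph{tame} if it has an expansion $\sum f_{k,d}\,e^{kx+d\cdot\mu}$, with $k$ and $d$ rational of bounded denominator, such that:
\begin{itemize}
\item[(a)] each $f_{k,d}$ is a rational function of a fixed root of $q$;
\item[(b)] for $\mu\in\cK'$ and real $x$ strictly between the adjacent vertices, only finitely many exponents $kx+d\cdot\mu$ exceed any given number.
\end{itemize}
Each coefficient of a product of tame functions is a finite sum. So $\partial_\hbar$ is a derivation on such formal series, and identities between tame functions may be differentiated.

The iteration \eqref{iter} also converges in the sense of (b): replace each norm by the largest exponent, and take $z_\pm$ close to the edge. Hence the $h_{e,\omega}$ are tame with leading term $1$. By \eqref{Gamma}, the matrices $\mathsf Je^{-S}$, $\Phi_ve^{-S}$ and their inverses are tame. Therefore $G_v^{\pm1}$ is tame on the side of $e_*$, where $\beta=0$. On the other side it has the same Fourier coefficients, and (b) holds because the $e^{\beta_{v,e}}$ are power series. So $G_v^{\pm1}$ is tame on both sides, and then so is $\mathrm{diag}(e^{\beta_{v,e}})=\mathsf J^{-1}G_v\Phi_v$. In particular, the $\Pi_{m,d}$ are rational functions of a root of $q$.

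\section{The determinant formula}\label{determinant}
\subsection{Gluing the vertices}
By Lemma \ref{modes}(ii), the coefficients of one solution at the two ends of a bounded edge are related by
\begin{equation}\label{match}
\phi^{v'}_{e,-r}=U_r\phi^v_{e,r},\qquad U_r=\mathrm{const}\cdot(-1)^{r-1/2}e^{\gamma_e-\theta t_er}\qq^{f_er^2/2}.
\end{equation}
Let $\phi$ be the vector of all growing coefficients at both ends of all bounded edges, and put $(K\phi)^{v'}_{e,-r}=U_r(A_v\phi^v)_{e,r}$ for $r>0$. Then \eqref{match} reads $\phi=K\phi+\phi_0$, where $\phi_0$ comes from the growing coefficients on the unbounded edges. With the weights $e^{\theta t_e|r|/2}$ the entries of $K$ are summable, provided $T>4R$. So
$$\tau(\mu)=\det(I-K)$$
is holomorphic in $\Omega_T$, and its expansion in principal minors converges absolutely.

A solution $\phi$ gives an entire solution of $H\psi=0$: over each $x$, add the contributions of the edges and vertices lying there. If $\phi\ne0$, this solution is non-zero by Lemma \ref{casorati}, since for large $T$ every edge lies over some gap. For $\mu\in\Omega'$, Lemma \ref{gauge} shows that a solution near $v$ is the sum of a solution of $P_v$ and of series on the other edges. In that case every entire solution with finitely many growing modes on the unbounded edges arises in this way.

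\begin{lemma}\label{tau}
For $\bn\in\ZZ^{\Delta^\circ}$ there are functions $u_\bn=\exp(\pm i\bn\cdot\Pi^{\rm inst}+\text{a polynomial in }\mu)$ such that
$$\tau(\mu)=u_\bn(\mu)\,\tau(\mu+2\pi i\bn),\qquad\tau(\mu)=\sum_\bn u_\bn(\mu)\,Z(\mu+2\pi i\bn).$$
\end{lemma}
\begin{proof}
A principal minor of $K$ is a product of factors $U_r$ and minors of the $A_v$. Its \emph{flux} through an edge is the difference between the numbers of its indices at the two ends. The minor vanishes unless the fluxes form a cycle, that is, an integer combination of boundaries of bounded faces.

For zero flux, the indices on $e$ are $-b_k-\frac12$ at $v$ and $-a_k-\frac12$ at $v'$, where $(a_k|b_k)$ is a partition $\lambda_e$. Proposition \ref{vertex}(iii) gives the two vertices with the signs $(-1)^{\sum b_k}$ and $(-1)^{\sum a_k}$. Each $k$ also contributes a transposition, so the total sign is $(-1)^{|\lambda_e|}$. On the other hand,
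$$\prod_kU_{a_k+1/2}\,U^{-1}_{-b_k-1/2}=(-e^{-\theta t_e})^{|\lambda_e|}\qq^{f_e\varkappa(\lambda_e)/2}.$$
Thus the terms of zero flux add up to $Z(\mu)$.

The shift $\mu\mapsto\mu+2\pi i\bn$ does not change $H$, $G_e$, $P_v$ or $\cW_v$. It rescales the modes on $e=\{m,m'\}$ and shifts their labels by $\bn_m-\bn_{m'}$, where $\bn=0$ on the boundary. Take a large finite window of modes on each bounded edge. Consider the elements of $\bigoplus\cW_v$ which have no growing modes outside the windows, and impose \eqref{match} inside the windows, with each $U_r$ multiplied by its own indeterminate. This is a square linear system. Its determinant is a polynomial in the indeterminates, and up to a constant factor it does not depend on the bases.

In either labeling, this polynomial is a monomial times the sum of the terms of $\tau$ supported in the windows, and different terms carry different monomials. Hence the terms of $\tau(\mu+2\pi i\bn)$ are those of $\tau(\mu)$ divided by one of them, which we call $u_\bn$. The terms of zero flux correspond to the terms with fluxes $\bn_m-\bn_{m'}$. This proves both formulas. Finally, $u_\bn$ is a constant times a product of factors $U_r$, so it has the stated form by \eqref{Pi}.
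\end{proof}

\subsection{The resolvent}
Here $\mu$ is real, so all the $c_m$ are positive. We denote by $H$ also the Friedrichs extension, which has the same form domain as $H_\partial$.

Let $\psi$ be an entire solution with only decaying modes on the unbounded edges. Since $n_1x+n_2y_e(x)\le\cT_e(x)+C$ for $n\in\Delta$, formula \eqref{shift} shows that every $W_{n/2}\psi$ decays exponentially on $\RR$. Approximating $\psi$ by $e^{-\delta x^2}\psi\in\cD$, we see that it lies in the form domain. Then $\psi\in\ker H$, so $\psi=0$. Therefore
\begin{equation}\label{nonzero}
\tau(\mu)\ne0\qquad\text{for real }\mu\in\Omega_T .
\end{equation}

Now let $\mu\in\Omega'$. The solutions of $H\psi=0$ form a bundle of rank $N$ in the variable $e^{\theta x}\in\CC^*$, and the decaying modes extend it to $\PP^1$. It has no sections. Twisting by $\mathcal O(1)$ at $x=+\infty$ admits $N$ growing modes, and by \eqref{nonzero} their coefficients can be prescribed freely. So the twisted bundle is trivial. Let $\psi_1,\dots,\psi_N$ be a basis of its sections, and let $\Psi=(\vec\psi_1,\dots,\vec\psi_N)$, an entire invertible matrix. Put $\psi_i^*=-(\Psi^{-1})_{ij_-}/a_{j_-}$. Then
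\begin{equation}\label{biorth}
\sum_i\psi_i(x+j\ep)\psi_i^*(x)=\begin{cases}0,&j_-<j<j_+,\\ 1/a_{j_+}(x),&j=j_+.\end{cases}
\end{equation}

\begin{proposition}\label{resolvent}
On $\cD$, the operator $H^{-1}$ has the kernel
$$\mathsf R(x,x')=\frac1\ep\,\frac{\sum_i\psi_i(x)\psi_i^*(x')}{e^{\theta(x-x')}-1}.$$
If $m\in\Delta^\circ$ and a dot denotes $\partial/\partial\log c_m$, then
\begin{equation}\label{malgrange}
(\log\Xi)^{\textstyle\cdot}=\frac i{2\pi}\int_{\im x=-\hbar m_2/2}\tr\big(\Psi'\Psi^{-1}M^{-1}\dot M\big)\,dx .
\end{equation}
\end{proposition}
\begin{proof}
The functions $\psi_i$ and $\psi_i^*$ grow at most exponentially in horizontal strips. For $f\in\cD$ put
$$w_i(x)=\frac1\ep\int_{\im x'=\im x-\hbar/2}\frac{\psi_i^*(x')f(x')}{e^{\theta(x-x')}-1}\,dx'.$$
These functions are entire, and $\nabla w_i=\psi^*_if$ by the residue theorem. By \eqref{biorth}, the function $\psi=\sum\psi_iw_i$ satisfies $H\psi=f$. In horizontal strips $w_i=O(\min(1,|e^{-\theta x}|))$. So $\psi$ has the same bounds as a solution with decaying modes, and it lies in the form domain. Thus $\psi=H^{-1}f$.

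By \eqref{biorth}, $\mathsf R$ is holomorphic for $j_-\hbar<\im(x-x')<j_+\hbar$. We have $(\log\Xi)^{\textstyle\cdot}=c_m\Tr(W_{m/2}H^{-1}W_{m/2})$. This operator is positive and of trace class. Its kernel is continuous, with diagonal $e^{m_1x}\mathsf R(x+\frac12\ep m_2,x-\frac12\ep m_2)$. By Mercer's theorem,
$$(\log\Xi)^{\textstyle\cdot}=\frac1{2\pi i}\int_{\im x=-\hbar m_2/2}a_{m_2}(x)\sum_i\psi_i'(x+\ep m_2)\psi_i^*(x)\,dx .$$
The only non-zero entry of $M^{-1}\dot M$ is $a_{m_2}/a_{j_-}$, in position $(j_-,m_2)$. This gives \eqref{malgrange}.
\end{proof}

\subsection{The trace formula}
Let $\cE=\sum_{m\in\Delta}\mu_m\partial_{\mu_m}+\hbar\partial_\hbar$ be the Euler operator, applied to series term by term.

\begin{proposition}\label{trace}
The series $\cE\Pi_m$ converge absolutely in $\Omega'$. For real $\mu\in\Omega'$ and $m\in\Delta^\circ$,
\begin{equation}\label{derivative}
\frac{\partial}{\partial\mu_m}\log\frac\Xi\tau=\frac1{2\pi}\cE\Pi_m+\frac{\pi(6-\chi_m)}{6\hbar}-\frac{\hbar\chi_m}{48\pi}.
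\end{equation}
\end{proposition}
\begin{proof}
We evaluate \eqref{malgrange}. The answer will be linear in the derivatives $\dot\mu_n$, $n\in\Delta^\circ$, and the Jacobian of the mirror map is invertible, so this suffices. Since $\tr M^{-1}\dot M=0$, we may replace $\Psi$ by $\hat\Psi=e^{-\theta x/2}\Psi$.

\emph{Step 1. Reduction to the models.} Let $\delta$ be $\partial_x$ or $\hat\cE=\cE+x\partial_x$. Both commute with the shift by $\ep$. In the zone of $v$ write $G=G_v$, $g=G^{-1}\dot G$ and $\xi=\xi_v$. For $\Theta=\hat\Psi$ or $\Psi_v$ put
$$w(\delta,\Theta)=\tr(\delta\Theta\,\Theta^{-1}M^{-1}\dot M),\qquad k=\delta(G^{-1}\Theta)\,(G^{-1}\Theta)^{-1}.$$
We denote $k$ by $L$, $L_0$ and $L_1$ in the cases $(\partial_x,\hat\Psi)$, $(\partial_x,\Psi_v)$ and $(\hat\cE,\Psi_v)$, which are the only ones we use. By Lemma \ref{gauge},
$$k^+=M_vkM_v^{-1}+\delta M_v\,M_v^{-1},\qquad G^{-1}M^{-1}\dot MG=\dot\Lambda+M_v^{-1}g^+M_v-g .$$
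Therefore
\begin{equation}\label{key}
\begin{gathered}
w(\delta,\Theta)=\tr k\dot\Lambda+\nabla\tr kg+\cR(\delta),\\
\cR(\delta)=\tr\big(\delta G\,G^{-1}M^{-1}\dot M-\delta M_v\,M_v^{-1}g^+\big).
\end{gathered}
\end{equation}
Further, $\dot\Lambda=\dot\eta-\dot\xi\sigma$, the matrix $\dot\eta$ commutes with $M_v$, and $k^+=M_v(k+\sigma)M_v^{-1}$ for $k=L,L_0$. For these $k$ we get
\begin{equation}\label{key2}
\tr k\dot\Lambda=\nabla\cB^0(k)+\pi_v,\qquad\cB^0(k)=\tr\Big(\frac{x-\xi}\ep\,\dot\eta k-\frac12\dot\xi k^2\Big),
\end{equation}
where $\pi_v(x)$ is an affine function which does not depend on $k$. Put $\cB(k)=\cB^0(k)+\tr kg$.

Choose in each gap a point $a$ on the line of integration. These points divide the line into intervals $I_v$, one in each zone. Let $[\,\cdot\,]_v$ be the value at the right end of $I_v$ minus the value at the left end. By Cauchy's theorem, the integral in \eqref{malgrange} equals
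\begin{equation}\label{total}
\sum_v\Big(\int_{I_v}\big(\cR(\partial_x)+\pi_v\big)dx+\Big[\int_a^{a+\ep}\cB(L)\,dx\Big]_v\Big).
\end{equation}
On a gap we write $\hat\Psi=\Psi_vQ$ and $\mathsf j=Q'Q^{-1}$. Let $\mathsf j_0$ be the constant diagonal matrix whose entry at $(e,\omega)$ is $\rho-\theta/2$, where $e^{\ep\rho}=\omega$ and $0<\rho<\theta$.

\emph{Step 2. The outer zones.} Here $\dot\xi$, $\dot\eta$ and $\pi_v$ vanish, $\Phi_v=e^S$, and $L=S'+e^S\mathsf je^{-S}$. The matrix $e^{-\mathsf j_0x}Q$ is holomorphic and invertible at the corresponding point of $\PP^1$, so $\mathsf j$ is bounded. By \eqref{Gamma}, the entries $g_{\alpha'\alpha}$ with $e'=e$ decay exponentially.

By \eqref{ends}, the $(\alpha',\alpha)$ entry of $M_v^{-1}g^+M_v-g=G^{-1}M^{-1}\dot MG$ is of order $e^{m_1x+m_2y_e-\cT_{e'}}$. Taking suprema over a vertical line, we get for $e\neq e'$
$$|g_{\alpha'\alpha}|\le C\,|e^{m_1x+m_2y_e-\cT_{e'}}|\big/\max(1,|e^{y_e-y_{e'}}|).$$
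Together with \eqref{shift}, this shows that on the segment $[a,a+\ep]$
$$|L_{\alpha\alpha'}g_{\alpha'\alpha}|\le C\,|e^{m_1x+m_2y_e-\cT_e}|^{1/2}\,|e^{m_1x+m_2y_{e'}-\cT_{e'}}|^{1/2}.$$
Since $m$ is interior, each factor decays exponentially. So the terms of \eqref{total} at infinity vanish. The same estimates show that, in the outer zones, $\cR(\delta)$, $\tr L_0g$ and $\tr L_1g$ contain only decaying exponentials of $x$.

\emph{Step 3. The non-local part.} Let $\cL$ be the expression \eqref{total} with $L_0$ in place of $L$. The last property of $\Phi_v$ stated after \eqref{model} gives $\dot\Phi_v\Phi_v^{-1}=\frac{x-\xi}\ep\dot\eta-\dot\xi L_0$. Hence
$$\cB(L)-\cB(L_0)=\tr\big(\mathsf j\,\Psi_v^{-1}\dot\Psi_v-\tfrac12\dot\xi\,\mathsf j^2\big).$$
On the gap between the zones of $v$ (left) and $v'$ (right) we have $\Psi_v=\Psi_{v'}e^\gamma$, with $\gamma$ diagonal and independent of $x$. The entries of $\gamma$, summed over the gaps along a bounded edge $e$, give $\gamma_e$. Put $\zeta=\xi_{v'}-\xi_v$. Then \eqref{total} equals
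$$\cL+\sum_{\rm gaps}\int_a^{a+\ep}\tr\big(\mathsf j\dot\gamma+\tfrac12\dot\zeta\,\mathsf j^2\big)dx .$$

Every solution on a gap is uniquely the sum of one which extends to the left and one which extends to the right, each with only decaying modes at infinity. Let $\mathsf P$ be the projection onto the first summand. In the frame $\Psi_v$ it has the kernel
$$\frac{Q(x)Q(x')^{-1}}{2\ep\sinh\frac\theta2(x'-x)},\qquad x'\in[a,a+\ep],\quad\re x<\re a.$$
The same formula with $e^{\mathsf j_0x}$ in place of $Q$ gives the projection $\mathsf P_0$ onto the modes $e^{\rho x}$ with $\rho>0$. The difference of the two kernels is regular. Expand it to first order at $x=x'$, and use that the block of $\mathsf j_0$ belonging to $e$ has trace $0$, while its square has trace $\theta^2(s_e-s_e^{-1})/12$. We obtain
\begin{multline}\label{nonlocal}
\frac i{2\pi}\int_a^{a+\ep}\tr\big(\mathsf j\dot\gamma+\tfrac12\dot\zeta\,\mathsf j^2\big)dx\\
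=\sum_{e,\rho}(\dot\gamma+\rho\dot\zeta)(\mathsf P-\mathsf P_0)_{\rho\rho}-\frac{\pi\dot\zeta}{12\hbar}\Big(N-\sum_e\frac1{s_e}\Big).
\end{multline}

On an unbounded edge the diagonal entries of $\mathsf P-\mathsf P_0$ vanish by the definition of $\mathsf P$. On a bounded edge with left end $v$, we find $\mathsf P_{rr}$ by solving the matching conditions with one of them changed to $\phi^{v'}_{e,-r}=U_r(\phi^v_{e,r}-1)$, and reading off $\phi^v_{e,r}$. By Cramer's rule, for either sign of $r$,
$$(\mathsf P-\mathsf P_0)_{rr}=U_r\,\partial\log\tau/\partial U_r .$$
By \eqref{match}, the numbers $\dot\gamma+\rho\dot\zeta$ add up along the edge to $\dot U_r/U_r$. So the first terms of \eqref{nonlocal} add up to $(\log\tau)^{\textstyle\cdot}$.

Since $\sum\dot\zeta=0$, the second terms add up to $\frac\pi{12\hbar}\sum\dot t_e$. This sum includes the rates of change of the lattice lengths of the unbounded edges. Let $\mu_n$ grow at unit rate. The sides of its face grow at the total rate $12-\chi_n$, by Noether's formula for a smooth toric surface. At each of the $\chi_n$ corners the third edge shrinks at unit rate. Thus
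\begin{equation}\label{step3}
\Big(\log\frac\Xi\tau\Big)^{\textstyle\cdot}=\frac i{2\pi}\cL+\sum_n\dot\mu_n\frac{\pi(6-\chi_n)}{6\hbar}.
\end{equation}

\emph{Step 4. The local part.} The integrands in $\cL$ are polynomials in $x$ with periodic coefficients. For such a function $f$, let $\la f\ra$ be the polynomial obtained by averaging the coefficients. By \eqref{key} and \eqref{key2}, the derivative of $\cL$ with respect to any of the points $a$ is $w(\partial_x,\Psi_v)-w(\partial_x,\Psi_{v'})=0$. Now $f-\la f\ra$ has a primitive with zero mean. The contributions of these primitives at $a$ add up to a function of $a$ with zero mean and zero derivative, so they cancel. At infinity they vanish by Step 2. We may therefore replace all integrands by their means. The outer zones then drop out, and $\cL$ becomes a polynomial in $\mu$ whose coefficients are tame and holomorphic in $\Omega'$.

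The function $S_{v,e}$ is homogeneous of degree one in $(x,\mu,\hbar)$, so $\hat\cE S_{v,e}=S_{v,e}$. For tame $f_1$ and $f_2$ we have $\partial_x\la f_1\hat\cE f_2\ra=\la f_1f_2'\ra$. Hence, for any tame matrix $f$,
$$\partial_x\la\cR(\hat\cE)\ra=\la\cR(\partial_x)\ra,\qquad\partial_x\la\tr L_1f\ra=\la\tr L_0f\ra .$$
These are the primitives we need. Using \eqref{key} with $\delta=\hat\cE$, we find that the zone of $v$ contributes to $\cL$ the amount $[\la w(\hat\cE,\Psi_v)\ra]_v+V_v$, where
\begin{equation}\label{V}
V_v=\int_{I_v}\pi_v\,dx+\Big[\int_a^{a+\ep}\la\cB^0(L_0)\ra dx-\la\tr L_1\dot\Lambda\ra(a)\Big]_v .
\end{equation}
The matrix $\mathsf Je^{-S}$ transforms $M$ into $\mathrm{diag}(\omega e^{\nabla S_e})$. So the diagonal entries of $\Psi_v^{-1}M^{-1}\dot M\Psi_v$ have means $\dot y_e$, and on each gap
$$\la w(\hat\cE,\Psi_v)\ra-\la w(\hat\cE,\Psi_{v'})\ra=\sum_es_e\dot y_e\,\cE\gamma .$$
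If $n$ is the lower and $n'$ the upper point of $e$, then $s_e\dot y_e=\dot\mu_n-\dot\mu_{n'}$, and the face of $n$ lies below $e$. By \eqref{Pi},
\begin{equation}\label{step4}
\cL=-i\sum_n\dot\mu_n\,\cE\Pi_n+\sum_vV_v .
\end{equation}

\emph{Step 5. The vertex constant.} By \eqref{key2}, the polynomial expression \eqref{V} does not depend on the ends of $I_v$. We put both ends at $\xi_v$, and measure $x$ from $\xi_v$. The edges which do not end at $v$ cancel.

Let $e_{\rm l}$ and $e_{\rm u}$ be the lower and the upper of the two legs on one side, with $s_{\rm l}=j_1-j_0$ and $s_{\rm u}=j_2-j_1$. Put $\varsigma=1$ if $e_*$ goes to the right and $\varsigma=-1$ otherwise. Since the triangle is unimodular, $\tilde\sigma_j=\sigma_{e(j)}-\sigma_{e_*}$ equals $\varsigma/(s_{\rm l}s_*)$ for $j<j_1$ and $-\varsigma/(s_{\rm u}s_*)$ for $j\ge j_1$. Also
$$\cT'_{e_*}-\cT'_{e(j)}=\varsigma/s_*-j_1\tilde\sigma_j,\qquad\varsigma\dot\xi=s_{\rm l}s_{\rm u}(\dot y_{\rm u}-\dot y_{\rm l}).$$

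Apply \eqref{Gamma} to $H_v$, for which $\Gamma$ tends at infinity to the constant block diagonal matrix. It shows that the means in \eqref{V} may be computed as if $\Phi_v$ were diagonal. The logarithms of the entries are $\Sigma_j=S_{e(j)}(x+j\ep)-\tilde D_j$ on the side with two legs, and $\Sigma_j^*=S_{e_*}(x+j\ep)-\tilde D_j$ on the other. With one function $b(x)$ independent of $j$,
\begin{gather*}
\partial_x\Sigma_j=b+\tilde\sigma_j\Big(\frac x\ep+\frac{j_1}2-1\Big),\qquad\partial_x\Sigma^*_j=b-\frac\varsigma{2s_*}-(j-j_1+1)\tilde\sigma_j,\\
(\Sigma_j^*-\Sigma_j)(0)=-\frac{\ep j}2\Big((j-j_1)\tilde\sigma_j+\frac\varsigma{s_*}\Big).
\end{gather*}
Both derivatives sum over $j$ to $s_*b$, so the term with $\dot\eta$ drops out. Summing squares of arithmetic progressions gives
$$\frac1\ep\int_0^\ep\sum_j\big((\partial_x\Sigma_j^*)^2-(\partial_x\Sigma_j)^2\big)dx=\frac{s_{\rm l}s_{\rm u}+1-3(j_1-1)^2}{12s_{\rm l}s_{\rm u}s_*}.$$
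Therefore
\begin{align*}
\frac{V_v}\ep&=(\dot y_{\rm l}-\dot y_{\rm u})\frac{s_{\rm l}s_{\rm u}+1-3(j_1-1)^2}{24s_*}\\
&\qquad+\frac{\dot y_{\rm l}}{2s_{\rm l}s_*}\sum_{j=j_0}^{j_1-1}j(j-j_0)+\frac{\dot y_{\rm u}}{2s_{\rm u}s_*}\sum_{j=j_1}^{j_2-1}j(j_2-j)\\
&=\frac{s_{\rm l}\dot y_{\rm l}-s_{\rm u}\dot y_{\rm u}}{24}-\frac{j_0^2\dot y_{\rm l}-j_2^2\dot y_{\rm u}}{8s_*}.
\end{align*}
Let $n$ be a point of $v$, and let $p,p'$ be the sides of $v$ issuing from $n$, with $p\wedge p'=1$. Whether $n$ is the lowest, the middle or the highest point, the coefficient of $\dot\mu_n$ in the last expression is
$$\frac1{24}-\frac{n_2^2}{8p_2p_2'}=\frac1{24}-\frac{n_2^2}8\Big(\frac{p_1}{p_2}-\frac{p_1'}{p_2'}\Big).$$
The second term telescopes around an interior point. So $\sum_vV_v=\frac\ep{24}\sum_n\dot\mu_n\chi_n$.

Now \eqref{step4} identifies the formal series $\cE\Pi_n$ with expansions of functions holomorphic in $\Omega'$, which proves their convergence. Together with \eqref{step3} it gives \eqref{derivative}.
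\end{proof}

\subsection{The main theorem}
Let $J_0(\mu)$ be a cubic polynomial such that
$$\frac{\partial J_0}{\partial\mu_m}=\frac{\Ar_m}{2\pi\hbar}+\frac{\pi(6-\chi_m)}{6\hbar}-\frac{\hbar\chi_m}{48\pi},\qquad m\in\Delta^\circ .$$
It exists because, for $m\ne n$, the derivative $\partial\Ar_m/\partial\mu_n$ equals $-t_e$ if $e=\{m,n\}$ is an edge and vanishes otherwise.

\begin{theorem}\label{main}
For every convex lattice polygon with an interior lattice point, and every regular triangulation of it using all lattice points, there is a number $T$ with the following properties.
\begin{itemize}
\item[(i)] There is a series $F=\sum_dF_d(\hbar)e^{d\cdot\mu}$, with coefficients rational in a root of $q$, such that $\partial F/\partial\mu_m=\Pi_m^{\rm inst}$ for $m\in\Delta^\circ$. For admissible $\hbar$, the series $F$, $\cE F$ and $Z$ converge absolutely in $\Omega_T$.
\item[(ii)] Let $\hbar$ be admissible, let the masses be positive, and let $\mu\in\Omega_T$. Put $J=J_0+\frac1{2\pi}(\cE-1)F$. Then
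$$\Xi=\mathcal N\sum_{\bn\in\ZZ^{\Delta^\circ}}e^{J(\mu+2\pi i\bn)}\,Z(\mu+2\pi i\bn).$$
The sum converges absolutely, and $\mathcal N\neq0$ depends only on $\hbar$ and the masses.
\item[(iii)] Let $\hbar_0>0$ be arbitrary, and fix coefficients $c$ with positive masses and $\mu(c,\hbar_0)\in\Omega_T$. Then the right side in (ii) tends to $\Xi(c,\hbar_0)$ as $\hbar\to\hbar_0$ through admissible values.
\end{itemize}
\end{theorem}
\begin{proof}
Fix a real point $\mu^0\in\Omega'$; it can be chosen independently of $\hbar$. All exponents in $\Pi_m^{\rm inst}$ satisfy $d\cdot\mu<0$ on $\cK$. So by Proposition \ref{trace} the series $\cE\Pi_m$ converge absolutely for $\re\mu\in\mu^0+\cK$. This region contains $\Omega_T$ once $T$ is increased. By Lemma \ref{det}, \eqref{nonzero} and analytic continuation, \eqref{derivative} holds for all real $\mu\in\Omega_T$.

The right side of \eqref{derivative} is therefore a gradient in the interior variables. Comparing the terms $(d\cdot\mu)e^{d\cdot\mu}$ in the mixed derivatives gives $d_n\Pi_{m,d}=d_m\Pi_{n,d}$ for $m,n\in\Delta^\circ$. Hence $\Pi_m^{\rm inst}=\partial F/\partial\mu_m+\Pi_m^{\rm mass}$, where $F_d=\Pi_{m,d}/d_m$ for any interior $m$ with $d_m\ne0$, and $\Pi_m^{\rm mass}$ depends only on the masses.

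For fixed masses the set of $\mu\in\Omega_T$ is convex. Integrating \eqref{derivative} and continuing to complex interior $\mu$, we get
$$\Xi=\mathcal N e^{\tilde J}\tau,\qquad\tilde J=J+\frac1{2\pi}\sum_{m\in\Delta^\circ}\mu_m\,\cE\Pi_m^{\rm mass}.$$
The determinant $\Xi$ is a single-valued function of $c$. So the first formula of Lemma \ref{tau} gives
$$e^{\tilde J(\mu+2\pi i\bn)}=u_\bn(\mu)\,e^{\tilde J(\mu)}.$$
The difference $\tilde J(\mu+2\pi i\bn)-\tilde J(\mu)$ is a polynomial plus $i\sum\bn_m(\partial F/\partial\mu_m+\cE\Pi_m^{\rm mass})$. But $\log u_\bn$ contains no terms of the form $(d\cdot\mu)e^{d\cdot\mu}$. Hence $\Pi_m^{\rm mass}=0$ and $\tilde J=J$, which proves (i).

The second formula of Lemma \ref{tau} now gives (ii). Part (iii) follows from (ii), because $\Xi$ and the mirror map are continuous in $\hbar$.
\end{proof}

\begin{remark}
For local $\PP^2$ with unit masses, $\Ar_0=\frac92\mu_0^2$ and $\chi_0=3$. So
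$$J_0=\frac{3\mu_0^3}{4\pi\hbar}+\Big(\frac\pi{2\hbar}-\frac\hbar{16\pi}\Big)\mu_0 .$$
For local $\PP^1\times\PP^1$ with unit masses, $\Ar_0=4\mu_0^2$ and $\chi_0=4$, and the linear coefficient is $\frac\pi{3\hbar}-\frac\hbar{12\pi}$. Both agree with \cite{GHM}.
\end{remark}

\begin{remark}
The operator $H$, defined by its form, has a kernel exactly when $\Xi=0$. So in $\Omega_T$ the vanishing of the sum in (ii) is the exact quantization condition, as predicted in \cite{GHM,CGM}. In genus one the zeros of $\Xi$ in $c_0$ are the eigenvalues of $-H_\partial$. For the five toric del Pezzo surfaces all the $\re t_e$ tend to infinity with $|c_0|$. In these cases the theorem covers all positive masses and all but finitely many eigenvalues.
\end{remark}

\begin{thebibliography}{99}
\bibitem{FT} L.D. Faddeev, L.A. Takhtajan, ``On the spectral theory of one functional-difference operator from conformal field theory'', arXiv preprint, 2014; \emph{Izv. Math.}, \textbf{79}:2 (2015), 388--410.
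\bibitem{ADKMV} M. Aganagic, R. Dijkgraaf, A. Klemm, M. Mari\~no, C. Vafa, ``Topological strings and integrable hierarchies'', \emph{Commun. Math. Phys.}, \textbf{261} (2006), 451--516.
\bibitem{ACDKV} M. Aganagic, M.C.N. Cheng, R. Dijkgraaf, D. Krefl, C. Vafa, ``Quantum geometry of refined topological strings'', \emph{JHEP}, \textbf{11} (2012), 019.
\bibitem{GHM} A. Grassi, Y. Hatsuda, M. Mari\~no, ``Topological strings from quantum mechanics'', \emph{Ann. Henri Poincar\'e}, \textbf{17} (2016), 3177--3235.
\bibitem{CGM} S. Codesido, A. Grassi, M. Mari\~no, ``Spectral theory and mirror curves of higher genus'', \emph{Ann. Henri Poincar\'e}, \textbf{18} (2017), 559--622.
\bibitem{HMMO} Y. Hatsuda, M. Mari\~no, S. Moriyama, K. Okuyama, ``Non-perturbative effects and the refined topological string'', \emph{JHEP}, \textbf{09} (2014), 168.
\bibitem{NS} N.A. Nekrasov, S.L. Shatashvili, ``Quantization of integrable systems and four dimensional gauge theories'', arXiv:0908.4052.
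\bibitem{M} M. Mari\~no, ``Les Houches lectures on non-perturbative topological strings'', arXiv:2411.16211.
\bibitem{KM} R. Kashaev, M. Mari\~no, ``Operators from mirror curves and the quantum dilogarithm'', \emph{Commun. Math. Phys.}, \textbf{346} (2016), 967--994.
\bibitem{LST} A. Laptev, L. Schimmer, L.A. Takhtajan, ``Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves'', \emph{Geom. Funct. Anal.}, \textbf{26} (2016), 288--305.
\bibitem{BGT} G. Bonelli, A. Grassi, A. Tanzini, ``Seiberg--Witten theory as a Fermi gas'', \emph{Lett. Math. Phys.}, \textbf{107} (2017), 1--30.
\bibitem{GGH} P. Gavrylenko, A. Grassi, Q. Hao, ``Connecting topological strings and spectral theory via non-autonomous Toda equations'', arXiv:2304.11027.
\bibitem{DKS} C.F. Doran, M. Kerr, S. Sinha Babu, ``$K_2$ and quantum curves'', arXiv:2110.08482.
\bibitem{KS} R. Kashaev, S. Sergeev, ``On the spectrum of the local $\PP^2$ mirror curve'', arXiv:1904.12315.
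\bibitem{FGZ} J. Fu, S. Guo, Q. Zhang, ``The inverse local-relative correspondence and the Nekrasov--Shatashvili vanishing blowup equation'', arXiv:2610.39127.
\bibitem{GZ} S. Guo, Q. Zhang, ``Canonical quantum curve I'', arXiv:2611.00997.
\bibitem{F} L.D. Faddeev, ``Discrete Heisenberg--Weyl group and modular group'', \emph{Lett. Math. Phys.}, \textbf{34} (1995), 249--254.
\bibitem{WYZ} Z. Wang, C. Yang, J. Zhou, ``On a proof of the ADKMV conjecture'', arXiv:2401.12726.
\bibitem{GL} P. Gavrylenko, O. Lisovyy, ``Fredholm determinant and Nekrasov sum representations of isomonodromic tau functions'', arXiv:1608.00958.
\bibitem{B} M. Bertola, ``The dependence on the monodromy data of the isomonodromic tau function'', \emph{Commun. Math. Phys.}, \textbf{294} (2010), 539--579.
\bibitem{AKMV} M. Aganagic, A. Klemm, M. Mari\~no, C. Vafa, ``The topological vertex'', \emph{Commun. Math. Phys.}, \textbf{254} (2005), 425--478.
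\bibitem{MOOP} D. Maulik, A. Oblomkov, A. Okounkov, R. Pandharipande, ``Gromov--Witten/Donaldson--Thomas correspondence for toric 3-folds'', \emph{Invent. Math.}, \textbf{186} (2011), 435--479.
\bibitem{OP} A. Okounkov, R. Pandharipande, ``Gromov--Witten theory, Hurwitz theory, and completed cycles'', \emph{Ann. of Math.}, \textbf{163} (2006), 517--560.
\end{thebibliography}
\end{document}
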